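# Which quantum symmetric pairs can be categorified?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We categorify the modified coideal algebra of every quasi-split quantum symmetric pair of symmetrizable Kac–Moody type, together with its action on each integrable highest weight module. The 2-category is defined in characteristic 2. We also show that, in finite type, a pair that is not quasi-split has no such categorification.

## 1. Introduction

### 1.1. Motivation

Khovanov–Lauda [KL3] and Rouquier [R] attached to every symmetrizable Cartan datum a 2-category that categorifies the modified quantum group. The last ingredient, its non-degeneracy, is due to Webster [We]. Quantum groups are special cases of the coideal algebras $\mathbf U^\imath$ of quantum symmetric pairs [Le, Ko]. These algebras are indexed by Satake diagrams, and they all have canonical bases [BW18, BW21]. It is natural to ask which of them can be categorified.

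Bao, Shan, Wang and Webster [BSWW] gave the first example, in quasi-split type AIII. Brundan, Wang and Webster treated the split pair of rank one [BWW1], and then all quasi-split pairs with a symmetric Cartan matrix [BWW2]. Two classes of pairs remained.

The first consists of the quasi-split pairs with a non-symmetric Cartan matrix. The 2-category of [BWW2] is defined only if $a_{ij}\equiv a_{ji}\pmod 2$ for all nodes $i,j$ fixed by the diagram involution, and its non-degeneracy is then conjectural. The parity condition excludes the split pairs of types B, C and F. It arises because a dot changes sign around a cup, while a quiver Hecke polynomial such as $x^2-y$ is not stable under this change. In characteristic 2 the problem disappears, but the known constructions divide by 2.

The second class consists of the pairs whose Satake diagram has black nodes. No categorification is known for these.

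### 1.2. Main results

Let $\mathcal A=\mathbb Z[q,q^{-1}]$, and let $\mathbf k$ be a field of characteristic 2.

**Theorem A** (Theorems 3.5 and 4.4). *For every quasi-split quantum symmetric pair of symmetrizable Kac–Moody type there is a graded $\mathbf k$-linear 2-category $\dot{\mathfrak U}^\imath$ whose Grothendieck group is the integral form ${}_{\mathcal A}\dot{\mathbf U}^\imath$ of Bao and Wang. Its 2-morphism spaces have bases of dotted reduced diagrams.*

In particular, ${}_{\mathcal A}\dot{\mathbf U}^\imath$ always has a basis with structure constants in $\mathbb N[q,q^{-1}]$.

**Theorem B** (Theorem 6.1). *For every dominant weight $\Lambda$, the 2-category $\dot{\mathfrak U}^\imath$ acts on a graded Krull–Schmidt category that categorifies the $\dot{\mathbf U}^\imath$-module $L(\Lambda)$.*

Call a pair *additively categorifiable* if it has the structure given by these two theorems, over any field. That is, a graded additive 2-category categorifies $\dot{\mathbf U}^\imath$, the standard generators are classes of 1-morphisms, and each $L(\Lambda)$ is categorified by a graded Krull–Schmidt 2-representation.

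**Theorem C** (Theorems A, B and 7.1). *Consider a Satake diagram of finite type with a white node in each connected component. The corresponding pair is additively categorifiable, for some choice of parameters, if and only if the diagram has no black nodes.*

The proof of Theorem A has two steps. When all the integers $d_i=i\cdot i/2$ are odd, we construct a form of the 2-category over $\mathbb Z[e^{\pi\sqrt{-1}/4}]$, in which 2 is not inverted. Its hardest relations follow from a division argument and are never computed. We then reduce modulo 2 and reach arbitrary $d_i$ by repeated folding, using Tate cohomology.

Several ideas come from earlier work. Our relations are modelled on those of [BWW2]. Realizing $B_i$ as $F_i\oplus E_{\tau i}$ with internal bubbles is an idea of Brundan, Wang and Webster, and we combine it with Webster's unfurling [We]. The folding uses the Brauer quotient [Br], in the spirit of [T] and [Lu, Ch. 14]. Section 6 uses an enlarged Dynkin diagram, as in [Li, FH]. Cyclotomic quotients in special types appear in [BBE, BSW].

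### 1.3. Structure of the paper

Section 2 recalls the coideal algebra. Section 3 defines the 2-category and proves its uniqueness, and Section 4 computes its Grothendieck group. Section 5 reduces its existence to the case of odd $d_i$, which is treated in Appendix A. Modules are categorified in Section 6. Section 7 deals with black nodes.

### 1.4. Future developments

We do not prove the non-degeneracy conjecture of [BWW2] as stated there. We do not compare the indecomposable 1-morphisms with the canonical basis. Theorem C leaves room for a triangulated categorification of the pairs with black nodes.

## 2. Preliminaries on coideal subalgebras

### 2.1. Notation and conventions

The rank $\operatorname{rk}$ of a graded free module is $\sum_b q^{-\deg b}$, summed over a homogeneous basis. On Grothendieck groups, $q$ acts by the shift that makes $X\mapsto\operatorname{rk}\operatorname{Hom}^\bullet(X,Y)$ linear. We write $\operatorname{Res}_u$ for the coefficient of $u^{-1}$, and rational functions are expanded in $u^{-1}$ unless we say otherwise.

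Fix a Cartan datum $(I,\cdot)$ with an involution $\tau$. Put $d_i=i\cdot i/2$, $a_{ij}=i\cdot j/d_i$ and $q_i=q^{d_i}$. Fix a root datum on which $\tau$ acts, with weight lattice $X$, simple roots $\alpha_i$ and linearly independent simple coroots $h_i$. The symbols $\mathbf f$, $\theta_i$, ${}_ir$, $\mathbf U$ and $\tilde K_i$ are as in [Lu].

### 2.2. The coideal category $\dot{\mathbf U}^\imath$

Write $I=I_0\sqcup I_+\sqcup\tau I_+$, where $I_0$ is the set of fixed nodes. Put $s_i=-1$ for $i\in I_0$. For $i\in I_+$ put $s_i=0$ and $s_{\tau i}=-a_{i,\tau i}$. Thus $s_i+s_{\tau i}=-a_{i,\tau i}$ for all $i$. Let
$$B_i=F_i+q_i^{s_i}E_{\tau i}\tilde K_i^{-1}.$$

The category $\dot{\mathbf U}^\imath$ has object set $X_\imath=X/(1+\tau)X$ and is generated by the $B_i:\lambda\to\lambda-\alpha_i$. The *profile* of $\lambda$ consists of the integers $\lambda_i=\langle h_i-h_{\tau i},\lambda\rangle$ and, for $i\in I_0$, the parities $t_i\in\{0,1\}$ of $\langle h_i,\lambda\rangle$. We use two known facts.

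* If $\dot{\mathbf U}^\imath1_\lambda$ is filtered by word length, then $B_{\mathbf i}1_\lambda\mapsto\theta_{\mathbf i}$ identifies the associated graded space with $\mathbf f$ [Ko, Prop. 6.2].
* The form ${}_{\mathcal A}\dot{\mathbf U}^\imath$ is generated by the divided powers of the $B_i$ for $i\notin I_0$ and the $\imath$divided powers of the $B_i$ for $i\in I_0$ [BW21].

Fix $\lambda$, and give $\mathbf f_\nu$ the weight $\lambda-\nu$. For $y\in\mathbf f$ of weight $\mu$, put
$$B_i\cdot y=\theta_iy+\frac{q_i^{1+s_i-\mu_i}}{1-q_i^{-2}}\;{}_{\tau i}r(y).\tag{2.1}$$

**Lemma 2.1.** *This defines a $\dot{\mathbf U}^\imath$-module. Let $\varphi(w)$ be the constant term of $w\cdot1$. If $w\in\dot{\mathbf U}^\imath1_\lambda$ satisfies $\varphi(w'w)=0$ for all $w'$, then $w=0$.*

*Proof.* By [Lu, 3.1.6], the operator (2.1) is the limit over $\mathbb Q((q^{-1}))$ of the action of $B_i$ on $L(\Lambda)$, as $\Lambda\to\infty$ in the class $\lambda$. So we have a module, and $w\mapsto w\cdot1$ is bijective by leading terms.

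For Lusztig's form on $\mathbf f$, the adjoint of left multiplication by $\theta_i$ is ${}_ir/(1-q_i^{-2})$. Hence, on each weight space, the adjoint of $B_i$ is a power of $q$ times $B_{\tau i}$. The hypothesis therefore makes $w\cdot1$ orthogonal to all of $\mathbf f$, and the form is non-degenerate. ∎

## 3. Coideal 2-categories

In this section we characterize the 2-category by its relations and its basis.

### 3.1. The definition

For $i\ne j$, write $d_j/d_i=m/n$ in lowest terms, and put $g=-a_{ij}/m\in\mathbb N$. Set
$$Q_{ij}(x,y)=(x^m+y^n)^g,\qquad Q_{ii}(x,y)=(x+y)^{-2}.$$

Let $Z_\lambda$ be the polynomial ring over $\mathbf k$ on variables $p_{i,n}$ of degree $2nd_i$. Here either $i\in I_+$ and $n\ge1$, or $i\in I_0$ and $n\geq 1$ is odd. For $i\in I_+$ put
$$P_i(u)=u^{-\lambda_i}\Big(1+\sum_{n\ge1}p_{i,n}u^{-n}\Big),\qquad P_{\tau i}(u)=Q_{i,\tau i}(u,u)/P_i(u).$$
For $i\in I_0$ put $P_i(u)=\sum_{n\ge0}p_{i,n}u^{-n-1}$, where $p_{i,0}=t_i$ and $p_{i,2n}=p_{i,n}^2$.

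We consider strict $\mathbf k$-linear 2-categories with object set $X_\imath$ whose 1-morphisms are the words in the $B_i$. They have the following 2-morphisms:

* elements of $Z_\lambda$, acting on $1_\lambda$;
* dots $x:B_i\to B_i$, of degree $2d_i$;
* crossings $\psi_{ij}:B_iB_j\to B_jB_i$, of degree $-i\cdot j$;
* $\operatorname{cup}_i:1_\lambda\to B_{\tau i}B_i1_\lambda$ and $\operatorname{cap}_i:B_{\tau i}B_i1_\lambda\to1_\lambda$, both of degree $d_i(1+s_i-\lambda_i)$.

We write $x_p$ for the dot on the $p$-th strand from the left, and $e$ for a cap followed by a cup. The *rotation* of a 2-morphism on two strands, and the *closure* of the last strand of an endomorphism, are
$$\rho(\phi)=(\operatorname{cap}\otimes1\otimes1)(1\otimes\phi\otimes1)(1\otimes1\otimes\operatorname{cup}),\qquad \operatorname{cl}(\phi)=(1\otimes\operatorname{cap})(\phi\otimes1)(1\otimes\operatorname{cup}).$$

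A *matching* between two words is a pairing of their letters. It must join equal labels across the diagram, and labels $i,\tau i$ on the same side. A diagram is *reduced* if it has no closed strand, no strand crosses itself, and no two strands cross twice. For each matching $m$, choose a reduced diagram $D_m$ with a marked point on each strand. A *standard diagram* is $D_m$ with dots at the marked points and a monomial of $Z_\lambda$ in the rightmost region.

**Definition 3.1.** Such a 2-category is a *coideal 2-category* if the following hold.

**(C1)** The zigzag identities hold, dots slide along cups and caps, and $\rho(\psi_{ij})=\psi_{\tau j,i}$.

**(C2)** $x_1\psi_{ij}+\psi_{ij}x_2=\delta_{ij}+\delta_{i,\tau j}\,e=\psi_{ij}x_1+x_2\psi_{ij}$.

**(C3)** With $P$ taken in the rightmost region,
$$\operatorname{cap}_i\,x_2^n\operatorname{cup}_i=\operatorname{Res}_u u^nP_i(u),\qquad \operatorname{cl}(\psi_{ii})=\operatorname{Res}_u\frac{P_{\tau i}(u)}{u+x}.$$

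**(C4)** Let $P_i$ and $P_i'$ be the series to the right and to the left of a strand $B_j$ with dot $y$. Then
$$P_i'=P_i\,\frac{Q_{\tau i,j}(u,y)}{Q_{ij}(u,y)}\quad(i\notin I_0),\qquad P_i'=P_i+\frac{\partial_uQ_{ij}(u,y)}{Q_{ij}(u,y)}\quad(i\in I_0).$$

**(C5)** Modulo the span of the dotted diagrams $e$, the product $\psi_{ji}\psi_{ij}$ equals $Q_{ij}(x_1,x_2)$ if $i\neq j$, and equals $0$ if $i=j$.

**(C6)** The two reduced diagrams in which three strands cross pairwise differ by a combination of standard diagrams for other matchings.

**(C7)** The standard diagrams form a basis of each space of 2-morphisms.

These conditions depend on $\lambda$ only through its profile. We may therefore use profiles as objects when convenient.

### 3.2. Straightening and uniqueness

Call a crossing *pure* if its two labels lie in the same $\tau$-orbit.

**Lemma 3.2.** *Assume (C1)–(C6). A diagram with $n$ crossings, $\ell$ of them pure, is a combination of standard diagrams with at most $n$ crossings, at most $\ell$ of them pure. Condition (C6) is not needed if $n\le2$, and (C5) is not needed if $n\le1$.*

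*Proof.* This is the straightening argument of [KL3, §3.2], by induction on $n$. Modulo diagrams with fewer crossings, (C2) lets dots pass crossings and (C6) allows triangle moves. Such moves connect any two reduced diagrams for the same matching. They turn a non-reduced diagram into one containing a bigon, a curl or a circle, which is removed by (C3)–(C5).

Every correction term has fewer pure crossings. For (C6), note that there is no other matching if the three strands lie in distinct orbits. If exactly two of them share an orbit, the other matchings have no pure crossing. ∎

The same proof works over any ring if the relations hold up to units. It also shows that (C7) is independent of the choice of the $D_m$.

For two endpoints $p,p'$, let $L_{pp'}$ be the sum of the dots at $p$ and $p'$. In the signed setting of Appendix A, we take their difference if the endpoints are on opposite sides. Modulo diagrams with fewer crossings, $L_{pp'}$ multiplies a standard diagram for $m$ by a linear form $L_{pp'}|_m$ in the marked dots. This form vanishes exactly when $m$ joins $p$ to $p'$.

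**Lemma 3.3.** *Suppose that the expansion of $\phi$ does not involve the matching $m_0$, and that $L_{pp'}\phi=0$ for every strand $\{p,p'\}$ of $m_0$. Then $\phi=0$.*

*Proof.* Otherwise, take a matching $m$ occurring in $\phi$ with the most crossings. Choose a strand $\{p,p'\}$ of $m_0$ that is not in $m$. Then $m$ occurs in $L_{pp'}\phi$. ∎

**Proposition 3.4.** *A coideal 2-category is unique up to a unique isomorphism matching the generators, and it is graded. The relations among strands with labels in a $\tau$-stable subset of $I$ depend only on that subset.*

*Proof.* Let $\Delta$ be the difference of the two sides of (C5), and let $m_0$ be the identity matching. By (C2), each $L_{pp'}\Delta$ is an explicit combination of diagrams with at most one crossing. Its expansion is therefore determined by (C1)–(C4). By Lemma 3.3, so is the expansion of $\Delta$.

The same argument applies to (C6), with $m_0$ the triple crossing and with diagrams having at most two crossings. Thus (C5) and (C6) become exact relations that do not depend on the 2-category. They are homogeneous, being the unique solutions of homogeneous equations. By Lemma 3.2 and (C7), they form a presentation together with (C1)–(C4). ∎

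**Theorem 3.5.** *A coideal 2-category $\mathfrak U^\imath$ exists for every $(I,\cdot,\tau)$.*

The proof is given in Section 5 and Appendix A. We write $\dot{\mathfrak U}^\imath$ for the graded additive idempotent completion of $\mathfrak U^\imath$. By (C7), its morphism categories are Krull–Schmidt.

## 4. The Grothendieck group of $\dot{\mathfrak U}^\imath$

In this section we deduce Theorem A from Theorem 3.5, following the strategy of [KL3] and [BSWW].

### 4.1. The filtration by width

Let $R_n$ be the quiver Hecke algebra on $n$ strands with parameters $Q_{ij}$. Let $H_n$ be the graded endomorphism algebra of the sum of all words $B_{\mathbf i}1_\lambda$ of length $n$. Let $J_n\subset H_n$ be the ideal generated by morphisms that factor through shorter words.

**Lemma 4.1.** $H_n/J_n\cong Z_\lambda\otimes R_n$.

*Proof.* If $m$ is not a permutation, we may choose $D_m\in J_n$. So the standard permutation diagrams span the quotient.

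Let $\delta=\prod_{p<p'}(x_p+x_{p'})$, acting at the top. Every matching from a shorter word joins two top endpoints, so each element of $J_n$ is killed by a power of $\delta$. A nonzero combination of permutation diagrams is not, as its leading term shows. Hence these diagrams form a basis of the quotient.

The dot-sliding and quadratic relations of $R_n$ hold in the quotient, by (C2) and (C5). They imply that the difference of the two sides of the braid relation is killed by the three forms $L_{pp'}$. That difference vanishes by (C6) and the proof of Lemma 3.3. ∎

The *width* of an indecomposable 1-morphism is the least length of a word containing it as a summand, up to shift. By Lemma 4.1, the indecomposables of width $n$ correspond to the indecomposable graded projective $R_n$-modules. By [KL2, R], filtering by width gives
$$\operatorname{gr}K_0(\dot{\mathfrak U}^\imath1_\lambda)\cong{}_{\mathcal A}\mathbf f,\qquad B_{\mathbf i}1_\lambda\mapsto\theta_{\mathbf i}.\tag{4.1}$$

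### 4.2. Graded ranks

**Lemma 4.2.** *The rank of $\operatorname{Hom}^\bullet(B_{\mathbf i}1_\lambda,1_\lambda)$ over $Z_\lambda$ is $\varphi(B_{\mathbf i}1_\lambda)$.*

*Proof.* Apply the letters of $\mathbf i$ from right to left, using (2.1). A letter $i$ either adds $\theta_i$ to the current monomial or deletes an occurrence of $\theta_{\tau i}$. So the contributions to the constant term are indexed by matchings.

Suppose the current weight is $\mu$, and $i$ deletes a $\theta_{\tau i}$ that stands behind letters of total weight $\beta$. This contributes the factor
$$q_i^{1+s_i-\mu_i}\,q^{\tau i\cdot\beta}/(1-q_i^{-2}).$$
In $D_m$, draw the corresponding strand across those letters and close it with a cap. These crossings and this cap have total degree
$$-i\cdot\beta+d_i\big(1+s_{\tau i}-(\mu+\beta+\alpha_{\tau i})_{\tau i}\big)=d_i(\mu_i-1-s_i)-\tau i\cdot\beta .$$
The dots on the strand account for the denominator. ∎

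### 4.3. Divided powers

**Lemma 4.3.** *The divided powers and $\imath$divided powers of $[B_i]1_\lambda$ lie in $K_0(\dot{\mathfrak U}^\imath)$.*

*Proof.* If $i\notin I_0$, no matching from $B_i^n$ to itself has a cup. So the nil-Hecke algebra acts on $B_i^n$, and the claim is standard.

Let $i\in I_0$. By Proposition 3.4, we may assume that $I=\{i\}$, $d_i=1$ and $\mathbf k=\mathbb F_2$. In this case Appendix A constructs a monoidal category $\mathcal N$ over $\mathbb Z$ that reduces to $\mathfrak U^\imath$.

The category $\mathcal N$ satisfies the nil-Brauer relations of [BWW1] with parameter $t_i$. Only $\psi^2=0$ and the braid relation are not stated in the appendix. Since curls vanish, (A.5) shows that $\psi^2$ commutes with the dots. So $\psi^2=0$ by Lemma 3.3. Now slide a dot along one strand of either side of the braid relation. This produces two diagrams containing a bigon, which vanish, and two reduced diagrams. The reduced diagrams and their signs are the same for both sides. So the braid relation also follows from Lemma 3.3.

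By [BWW1, Theorem B], the $\imath$divided powers therefore lie in $K_0(\mathcal N\otimes\mathbb Q_2)$, where idempotent completions are understood. Consider the maps
$$K_0(\mathcal N\otimes\mathbb F_2)\longleftarrow K_0(\mathcal N\otimes\mathbb Z_2)\longrightarrow K_0(\mathcal N\otimes\mathbb Q_2).$$
The first is bijective because idempotents lift. The second is bijective on associated graded modules. Indeed, Lemma 4.1 holds over both rings, and a nil-Hecke algebra is a matrix algebra over a polynomial ring. ∎

**Theorem 4.4.** *The assignment $B_i1_\lambda\mapsto[B_i1_\lambda]$ defines an isomorphism ${}_{\mathcal A}\dot{\mathbf U}^\imath\cong K_0(\dot{\mathfrak U}^\imath)$.*

*Proof.* Let $\mathcal F$ be the free $\mathbb Q(q)$-linear category on the $B_i1_\lambda$. It surjects onto $\dot{\mathbf U}^\imath$, and by (4.1) also onto $\mathbb Q(q)\otimes K_0$.

Suppose $w\in\mathcal F1_\lambda$ vanishes in $\mathbb Q(q)\otimes K_0$. Then so does every $w'w$, and Lemma 4.2 gives $\varphi(w'w)=0$. By Lemma 2.1, $w$ vanishes in $\dot{\mathbf U}^\imath$. In both quotients, the words of length at most $n$ span a space of dimension $\dim\mathbf f_{\le n}$. Hence the two kernels are equal.

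Lemma 4.3 now gives ${}_{\mathcal A}\dot{\mathbf U}^\imath\subset K_0$. Equality follows from (4.1), because monomials in divided powers span ${}_{\mathcal A}\mathbf f$. ∎

## 5. Folding of coideal 2-categories

In this section we prove Theorem 3.5, assuming the case where all $d_i$ are odd. We may take $\mathbf k=\mathbb F_2$. We use induction on the largest power of 2 dividing some $d_i$.

### 5.1. The unfolded datum

Call $i$ even or odd according to the parity of $d_i$. Form $\tilde I$ by replacing each even node $i$ with two nodes $i',i''$. For $i,j$ even and $k$ odd, put
$$i'\cdot j'=i''\cdot j''=\tfrac12\,i\cdot j,\qquad i'\cdot j''=0,\qquad i'\cdot k=i''\cdot k=\tfrac12\,i\cdot k.$$
Products of odd nodes are unchanged. This is a Cartan datum. The involution $\tau$ acts on it, preserving primes, and $I_+$ lifts to it.

By induction, $\tilde I$ has a coideal 2-category. By Proposition 3.4, the involution $\sigma$ exchanging $i'$ and $i''$ acts on it. Profiles for $I$ are the same as $\sigma$-fixed profiles for $\tilde I$, and $\alpha_i$ corresponds to $\alpha_{i'}+\alpha_{i''}$.

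Call two strands labelled $i'$ and $j''$ an *inert pair*. Their crossing squares to the identity, and dots pass through it. The bubbles of each copy pass through the strands of the other.

A triangle move involving an inert pair holds exactly. If the three labels lie in distinct $\tau$-orbits, this is clear from (C6). Otherwise one strand is inert for both others, so it slides exactly across any crossingless diagram on them. Then (C2) and Lemma 3.3 give the claim.

### 5.2. The Tate quotient

Put $B_i=B_{i'}B_{i''}$ for $i$ even, and identify $\sigma B_i$ with $B_i$ by the inert crossing. Then $\sigma$ acts as an involution on each space $H$ of 2-morphisms between words in the $B_i$, $i\in I$. The action respects both compositions. So the spaces
$$\hat H=H^\sigma/(1+\sigma)H$$
form a 2-category. We show that it is a coideal 2-category for $I$.

The *cable* of a diagram labelled by $I$ is obtained by doubling each even strand, with an inert crossing inserted at each cup and cap. An even dot is replaced by $x'x''$, and an even $p_{i,n}$ by $p_{i',n}p_{i'',n}$. A twist in a doubled strand slides along it by exact moves, and two twists cancel. Hence cables are $\sigma$-invariant. We take the cables of the generators as the generators of the folded 2-category. Isotopy invariance gives (C1).

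*Proof of (C7) and (C6).* Filter $H$ by the number of pure crossings. This filtration is $\sigma$-stable, since inert crossings are not pure. By the proof of Lemma 3.2, $\sigma$ permutes the standard basis of the associated graded space.

A strand never joins a primed label to a doubly primed one. So the fixed basis elements are exactly the classes of the cables of standard diagrams for $I$. Lift these by the cables themselves, and lift each free orbit by a pair $D,\sigma D$. This gives a $\sigma$-stable basis of $H$. Its fixed elements form a basis of $\hat H$, which is (C7).

The cables of the two sides of a triangle move agree modulo lower filtration. This gives (C6).

*Proof of (C2)–(C5).* Relations involving only odd labels are inherited.

Let $\phi$ be a 2-morphism involving only labels $i'$. Superimpose $\phi$ and $\sigma\phi$ to obtain $N(\phi)$. Their relative position does not matter, because all crossings between them are inert. The map $N$ respects both compositions. It is additive in $\hat H$, since the cross terms lie in the image of $1+\sigma$. Applying $N$ gives all relations involving only even labels.

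Finally, let $i$ be even and $k$ odd. Dots pass through their crossing. For the same reason as above, $F\mapsto F\cdot\sigma F$ is a ring homomorphism from polynomials in dots and bubbles to $\hat H$. It sends the dot $x'$ of $B_{i'}$ to the dot $x$ of $B_i$, and the dot $y$ of $B_k$ to $y^2$. Therefore
$$Q_{i'k}(x',y)\,Q_{i''k}(x'',y)=Q_{i'k}(x,y^2)=Q_{ik}(x,y).$$
This is (C5). Read as an identity of polynomials in $y$, it also gives (C4) for $P_k$ crossing $B_i$; for $k\in I_0$ one takes logarithmic derivatives. Applying the homomorphism to each coefficient in (C4) for $P_{i'}$ crossing $B_k$ gives (C4) for $P_i$. This completes the induction. ∎

## 6. Categorical action on highest weight modules

Fix a dominant weight $\Lambda$. Add two nodes $\infty$ and $\tau\infty$ to $I$, with
$$d_\infty=1,\qquad \infty\cdot\tau\infty=0,\qquad i\cdot\infty=\tau i\cdot\tau\infty=-d_i\langle h_i,\Lambda\rangle .$$
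Let $\varpi$ be the fundamental weight at $\infty$ for the enlarged datum, and let $o$ be its class.

In the coideal 2-category of the enlarged datum, consider the words $B_{\mathbf i}1_o$ that contain $\infty$ once and do not contain $\tau\infty$. Let $\mathcal M$ be the graded additive idempotent complete category they generate. Let $\mathcal M'$ be the subcategory generated in the same way by the words whose rightmost letter is in $I$. By Proposition 3.4, $\dot{\mathfrak U}^\imath$ acts from the left on both. Hence it acts on the additive quotient $\mathcal C(\Lambda)=\mathcal M/\mathcal M'$.

**Theorem 6.1.** *There is an isomorphism of $\dot{\mathbf U}^\imath$-modules $\mathbb Q(q)\otimes K_0(\mathcal C(\Lambda))\cong L(\Lambda)$.*

*Proof.* Let $W$ be the $\mathbf U$-submodule generated by $F_\infty v_\varpi$ in the module $L(\varpi)$ of the enlarged quantum group. Then $W\cong L(\Lambda)$. Grade $W$ by the number of lowering operators applied to $v_\varpi$.

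Let $V=\mathbb Q(q)\otimes K_0(\mathcal M)$, and let $V'$ be the span of the words in $\mathcal M'$. By Theorem 4.4, applying words to $v_\varpi$ gives a filtered surjection $V/V'\to W$. The proof of (4.1) applies to $\mathcal M$ and shows that $\operatorname{gr}(V/V')$ is a quotient of $W$. Hence $V/V'\cong W$.

The space $\mathbb Q(q)\otimes K_0(\mathcal C(\Lambda))$ is a quotient of $V/V'$. It therefore suffices to find $\dim W_n$ indecomposables of width $n$ in $\mathcal M$ that are not in $\mathcal M'$.

By [LV], the cyclotomic quotient of $R_n$ at $\varpi$ has $\dim W_n$ graded simple modules, up to shift, in the relevant weights. Let $M$ be one of them. It is killed by the idempotent of every word whose rightmost letter is in $I$. View $M$ as an $H_n$-module, with $J_n$ and the positive-degree part of $Z_o$ acting as zero. Let $P$ be the corresponding indecomposable, cut out by an idempotent $\mathsf e\in\operatorname{End}(B_{\mathbf i}1_o)$. Then $\mathsf eM\ne0$.

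Suppose that $P$ is a summand of $YB_j1_o$ with $j\in I$. By adjunction, $\mathsf e=\operatorname{cl}(\phi)$ for some endomorphism $\phi$ of $B_{\mathbf i}B_{\tau j}$. We show that the closure of every standard diagram kills $M$. Consider the last top endpoint and the last bottom endpoint.

* If they are joined, the closure contains a circle $\operatorname{cap}_j\,x^r\operatorname{cup}_j$ in the region $o$. This circle has positive degree, or else it equals $t_j=0$.
* If they lie on two through strands, or on a cup and a cap, choose $D_m=(D_1\otimes1)(1\otimes C)(D_2\otimes1)$. Here $C$ is $\psi$ or $e$, acting on the last two letters of a word of length at most $n+1$. The closure factors through a word of length at most $n$ ending in $j$ or $\tau j$.
* Otherwise, $m$ joins two of the other endpoints on the same side. We may then choose $D_m$ so that its closure lies in $J_n$.

Thus $\mathsf eM=0$, which is a contradiction. ∎

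## 7. Satake diagrams with black nodes

Now let $(I_\bullet,\tau)$ be a Satake diagram in which some white node $i$ is adjacent to a black node. Let $w_\bullet$ be the longest element for $I_\bullet$. The standard generators of $\mathbf U^\imath$ include $B_j=F_j$ for $j\in I_\bullet$, and
$$B_k=F_k+\varsigma_k\,T_{w_\bullet}(E_{\tau k})\tilde K_k^{-1}\qquad(k=i,\tau i).$$

We allow any parameters that specialize to a symmetric pair, such as those of [BW18]. Thus, at $q=1$, the element $B_k$ becomes $b_k=f_k+\vartheta f_k$ for $k=i,\tau i$, and $b_j=f_j$. Here $\vartheta$ is an involution of the Lie algebra $\mathfrak g$ that fixes $\mathfrak g_\bullet$ pointwise, and $\vartheta f_k$ is a root vector for $w_\bullet\alpha_{\tau k}$ [Ko].

Call a basis of $L(\Lambda)$ *positive* if all these $B_j$ and $B_k$ act by matrices over $\mathbb N[q,q^{-1}]$. In an additive categorification, the indecomposable objects give a positive basis. So part (a) below completes the proof of Theorem C.

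**Theorem 7.1.** (a) *If $\mathfrak g$ is of finite type, some $L(\Lambda)$ has no positive basis.*

(b) *For arbitrary $\mathfrak g$ and regular dominant $\Lambda$, no positive basis of $L(\Lambda)$ both contains $v_\Lambda$ and has all its components along $v_\Lambda$ in $\mathbb N[q,q^{-1}]v_\Lambda$.*

In particular, the positivity properties of $\imath$canonical bases fail for every such diagram.

*Proof.* (a) Suppose that every $L(\Lambda)$ has a positive basis. Put $z=\sum_{j\in I_\bullet}f_j+b_i+b_{\tau i}$. Traces and characteristic polynomials do not depend on the lattice used to specialize $q$. We may therefore compute them with nonnegative matrices.

*The element $z$ is not nilpotent.* The vector $\vartheta f_i$ is the highest weight vector of a simple $\mathfrak g_\bullet$-module with lowest weight vector $e_{\tau i}$. So the Lie algebra generated by $b_i$ and the $f_j$ contains $e_{\tau i}+\vartheta e_{\tau i}$. The Killing form pairs this element with $b_{\tau i}$ to give $2\kappa(e_{\tau i},f_{\tau i})\ne0$. Hence some nonempty word in the $f_j,b_i,b_{\tau i}$ has nonzero trace on $\mathfrak g$. By nonnegativity, so does some power of $z$.

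*The spectrum of $\operatorname{ad}z$ is not real.* Put $h=1+\operatorname{ht}(w_\bullet\alpha_i)$, so that $h\ge3$. Every root vector occurring in $z$ has height $-1$ modulo $h$. So $z$ is conjugate to $e^{2\pi\sqrt{-1}/h}z$. The spectrum is therefore stable under this rotation, and it is not $\{0\}$.

*The spectrum of $\operatorname{ad}z$ is real.* Conjugate the semisimple part of $z$ to an element $t$ of the Cartan subalgebra whose real part is dominant. For dominant $\Lambda$, the number $\Lambda(t)$ is an eigenvalue of $z$ on $L(\Lambda)$ with maximal real part. By the Perron–Frobenius theorem, the spectral radius $r$ is also an eigenvalue. Thus $r\le\operatorname{Re}\Lambda(t)\le|\Lambda(t)|\le r$, and $\Lambda(t)$ is real. This holds for all dominant $\Lambda$, so $t$ is real. We have reached a contradiction.

(b) Put $y=\vartheta f_{\tau i}$, a root vector for $\beta=w_\bullet\alpha_i$. Let $k_1,\dots,k_n$ be a sequence of weight $\beta$; note that $n\geq 2$. At $q=1$, the coefficient of $v_\Lambda$ in $b_{\tau i}b_{k_1}\cdots b_{k_n}v_\Lambda$ is
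$$\Lambda\big([\dots[y,f_{k_1}],\dots,f_{k_n}]\big)=(\Lambda,\alpha_{k_n})\;\kappa\big(y,[f_{k_1},\dots,[f_{k_{n-1}},f_{k_n}]\dots]\big),$$
where $\kappa$ is the invariant form. Choose the sequence so that this is nonzero. Exchanging $k_{n-1}$ and $k_n$ changes its sign. A basis as in (b) would make both coefficients nonnegative. ∎

## Appendix A. The construction for odd $d_i$

Assume that all $d_i$ are odd. We construct a signed version of $\mathfrak U^\imath$ over $\mathcal O=\mathbb Z[e^{\pi\sqrt{-1}/4}]$. Its reduction along $\mathcal O\to\mathbb F_2$ will satisfy Definition 3.1.

With $m,n,g$ as in §3.1, put $\Pi_{ij}(u,y)=(u^m-y^n)^g$ and $\Pi_{ii}(u,y)=(u-y)^{-2}$. Since $m$ and $n$ are odd,
$$\Pi_{ij}(-u,-y)=\Pi_{ji}(y,u)=(-1)^{a_{ij}}\Pi_{ij}(u,y).\tag{A.1}$$

### A.1. The ambient 2-category

Let $N=\operatorname{lcm}(d_i)$. A *colour over $i$* is a pair $a=(i,\zeta_a)$ with $\zeta_a^{N/d_i}=\pm1$. It is *positive* or *negative* according to this sign. Put $a^*=(\tau i,-\zeta_a)$, which has the opposite sign. Put $x_a(\xi)=\zeta_ae^{d_i\xi}$, so that $x_{a^*}=-x_a$.

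For a positive colour $b$ over $j$, we have
$$\Pi_{ij}(u,x_b(\eta))=\prod_a(u-x_a(\eta))^{\nu_{ab}},$$
where $a$ runs over the positive colours over $i$. The integers $-\nu_{ab}$ form a symmetric Cartan matrix.

Let $\mathfrak V$ be the cyclic Kac–Moody 2-category [BHLW] of this matrix over $\mathbb C$, with parameters $\pm(\xi-\eta)^{\nu_{ab}}$. Complete it with respect to its grading. For $a$ positive, write $F_a$ for the lowering generator and $F_{a^*}$ for its adjoint. Write $\xi,\eta$ for dots and $c_{ab}:F_aF_b\to F_bF_a$ for crossings. We use the following facts from [KL3, BHLW, We].

**(V1)** Diagrams are invariant under isotopy. Dotted reduced diagrams form a topological basis over the power series ring $\hat Z=\operatorname{End}(1_\mu)$. Modulo diagrams with fewer crossings, dots slide and triangle moves hold.

**(V2)** We have $c_{aa}^2=0$ and $\xi_1c_{aa}-c_{aa}\xi_2=c_{aa}\xi_1-\xi_2c_{aa}=\varepsilon_a$ with $\varepsilon_a=\pm1$. For $b\ne a$ we have $c_{ba}c_{ab}=\tilde Q_{ab}(\xi,\eta)$ modulo cup-caps. If $a,b$ have the same sign, then $\tilde Q_{ab}=\tilde Q_{a^*b^*}$ is the chosen parameter. Otherwise $\tilde Q_{ab}=1$, except that $\tilde Q_{aa^*}=-1$. We put $\tilde Q_{aa}=-(\xi-\eta)^{-2}$.

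**(V3)** The circle on $F_{a^*}F_a$ with $n$ dots is $\operatorname{Res}_\xi\xi^nO_a(\xi)$, where $O_aO_{a^*}=1$. For $a$ positive, $O_a$ is a nonzero scalar times $\xi^{-\mu_a}\exp(\sum_{n\ge1}\pi_{a,n}\xi^{-n}/n)$, and $\hat Z=\mathbb C[[\pi_{a,n}]]$. Crossing $F_b$ from right to left multiplies $O_a$ by $\tilde R_{ab}=\tilde Q_{ab^*}/\tilde Q_{ab}$.

**(V4)** For a power series $G$,
$$\operatorname{cl}\big(G(\xi_1,\xi_2)c_{aa}\big)=\varepsilon_a\operatorname{Res}_\eta\frac{G(\xi,\eta)\,O_{a^*}(\eta)}{\xi-\eta},$$
with the denominator expanded in powers of $\xi$.

Put $B_i=\bigoplus_aF_a$, summed over all colours over $i$. Let the dot $x$ act on $F_a$ by $x_a(\xi)$.

### A.2. Bubbles

For $a$ positive, let $\pi_a:\mathbb C[[\xi]]\to\hat Z$ be the continuous linear map with $1\mapsto\mu_a$ and $\xi^n\mapsto\pi_{a,n}$. Define
$$f_i(u)=\prod_a(u-\zeta_a)^{\mu_a}\exp\pi_a\Big(\log\frac{u-x_a(\xi)}{u-\zeta_a}\Big),$$
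with the product over the positive colours over $i$.

Each homogeneous component of $f_i^{\pm1}$ is a rational function of $u$ with finite poles only at these $\zeta_a$. The product $f_i(x_a(\xi))O_a(\xi)$ is a unit in $\hat Z[[\xi]]$. By (V3), crossing a positive $F_b$ over $j$ multiplies $f_i$ by $\Pi_{ij}(u,x_b(\eta))$. Crossing $F_{b^*}$ divides $f_i$ by the same factor.

Call $\mu$ a *lift* of $\lambda$ if $\deg f_i-\deg f_{\tau i}=\lambda_i$ for all $i$, and $\deg f_i\equiv t_i \pmod 2$ for $i\in I_0$. Lifts exist, and a colour over $i$ takes lifts of $\lambda$ to lifts of $\lambda-\alpha_i$. A 2-morphism between words on $1_\lambda$ will mean a family of matrices over $\mathfrak V$, one for each lift.

In this appendix, redefine $P_i$ as follows. For $i\in I_0$ put $P_i(u)=-f_i(-u)/(2uf_i(u))$. For $i\in I_+$ put $P_i(u)=\pm f_{\tau i}(-u)/f_i(u)$, with the sign that makes it monic. Define $P_{\tau i}$ by
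$$P_i(u)P_{\tau i}(-u)=-(2u)^{-a_{i,\tau i}}.\tag{A.2}$$
This identity also holds for $i\in I_0$. Put $\hat P_i=P_i+\delta_{i,\tau i}/(2u)$, which is regular at $u=0$.

By (A.1), crossing a strand $B_j$ with dot $y$ multiplies $P_i$ by the same function for every colour of that strand, namely
$$R_{ij}(u,y)=\pm\,\Pi_{\tau i,j}(-u,y)/\Pi_{ij}(u,y).\tag{A.3}$$
The sign depends only on $i$ and $j$, and it is $+$ for $i\in I_0$. We have
$$R_{\tau i,j}(-u,y)=R_{i,\tau j}(u,-y)=R_{ij}(u,y)^{-1}.$$
For $i\in I_0\cup I_+$ we also have $R_{ii}(u,y)=(u-y)^2(u+y)^{-a_{i,\tau i}}$.

Define $p_{i,n}$ as in §3.1, using the coefficients of $\hat P_i$. For $i\in I_0$ we have $p_{i,0}=t_i$. For even $n$, identity (A.2) reads
$$p_{i,n}=\sum_{r+s=n}(-1)^sp_{i,r}p_{i,s}.$$
So the even coefficients are integral polynomials in the odd ones.

Let $Z_\lambda$ now be the polynomial ring over $\mathcal O$ on the same variables as in §3.1. It embeds in $\hat Z$ for every lift. Indeed, up to constants, the power sums $\sum_a\pi_a(x_a^n)$ of the $f_i$ are linearly independent linear forms in the $\pi_{a,k}$. The $p_{i,n}$ are triangular in independent combinations of them.

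The sliding rules have integer coefficients. For $i\in I_0$ the rule is
$$\hat P_i\mapsto\hat P_iR_{ij}+\frac{1-R_{ij}}{2u},$$
and $(1-R_{ij})/(2u)$ is integral and congruent to $\partial_u\Pi_{ij}/\Pi_{ij}$ modulo 2. Thus $\hat P_i$ reduces to the series of §3.1, and the rules reduce to (C4).

### A.3. Cups and caps

For $a$ over $i$, the series
$$\iota_a=P_i(x_a(\xi))\,x_a'(\xi)/O_a(\xi)$$
is a unit in $\hat Z[[\xi]]$. View it as an endomorphism of $F_a$, with the bubbles on its right. Rotating $\iota_{a^*}$ gives another endomorphism of $F_a$, with the bubbles on its left.

These two endomorphisms are inverse to each other. It suffices to check this for $i\in I_0\cup I_+$. Put $x=x_a(\xi)$ and $y=x_a(\eta)$. By (V3) and (A.3), their product is
$$-P_i(x)P_{\tau i}(-x)\,\frac{x_a'(\xi)^2(\xi-\eta)^2}{R_{ii}(x,y)}\bigg|_{\xi=\eta},$$
and this equals 1 by (A.2).

Let $\mathbb A$ consist of all colours over $I_+$ and the positive colours over $I_0$. It contains one colour from each pair $\{a,a^*\}$. For $a\in\mathbb A$, multiply the cup $1\to F_{a^*}F_a$ by $\iota_a$, and the cap $F_aF_{a^*}\to1$ by $\iota_a^{-1}$. Leave the other cups and caps unchanged. Summing over colours defines $\operatorname{cup}_i$ and $\operatorname{cap}_i$.

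The zigzag identities hold, and $x$ changes sign along a cup or cap. A circle on $F_{a^*}F_a$ acquires the factor $\iota_a$, for every colour $a$. The residue theorem gives
$$\operatorname{cap}_i\,x_2^n\operatorname{cup}_i=\sum_a\operatorname*{res}_{u=\zeta_a}u^nP_i(u)=\operatorname{Res}_uu^n\hat P_i(u).$$
From now on, $\rho$ and $\operatorname{cl}$ refer to the new cups and caps.

### A.4. Leading coefficients of crossings

Let $a$ lie over $i$ and $b$ over $j$. Put $x=x_a(\xi)$ and $y=x_b(\eta)$. Crossing $F_a$ multiplies $\iota_b$ by the unit
$$S_{ba}=R_{ji}(y,x)/\tilde R_{ba}(\eta,\xi),\qquad\text{where}\quad S_{b^*a}=S_{ba^*}=S_{ba}^{-1}.$$
Modulo crossingless diagrams, we therefore have $\rho(c_{ab})=\omega_{ab}c_{b^*a}$. Here $\omega_{ab}=1$ if $b\in\mathbb A$, and $\omega_{ab}=S_{ba}$ otherwise. In both cases $\omega_{ab}/\omega_{ab^*}=S_{ba}$.

Rotation permutes the pairs of colours in cycles
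$$(a,b)\to(b^*,a)\to(a^*,b^*)\to(b,a^*),\qquad a,b\in\mathbb A.$$
The product of the four factors $\omega$ around such a cycle is $S_{ba}/S_{ab}=R_{ji}(y,x)/R_{ij}(x,y)$. By (A.1) and (A.3), this is a sign that depends only on $\{i,j\}$, and it is $1$ if $i=j$. Put $r=1$ if the sign is $1$, and $r=e^{\pi\sqrt{-1}/4}$ otherwise. Then $r^4$ equals the sign.

We now choose units $\gamma_{ab}\in\mathbb C[[\xi,\eta]]$, and write $\mathsf Q_{ab}=\gamma_{ab}\gamma_{ba}\tilde Q_{ab}$. Each variable stays attached to its own strand.

For $a\in\mathbb A$, put $\gamma_{aa}=\varepsilon_a(\xi-\eta)/(x-y)$, so that $\mathsf Q_{aa}=-(x-y)^{-2}$. For distinct $a,b\in\mathbb A$, the quotient $\Pi_{ij}(x,y)/\tilde Q_{ab}$ is a unit. So we can choose $\gamma_{ab}$ and $\gamma_{ba}$ such that
$$\mathsf Q_{ab}=\pm\Pi_{ij}(x,y),\tag{A.4}$$
where the sign depends only on $(i,j)$ and is $-$ for $i=j$. Extend $\gamma$ to all pairs by the rule $\gamma_{b^*a}=r^{-1}\omega_{ab}\gamma_{ab}$. This is consistent by the choice of $r$.

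For all $a$ and $b$, we then have $\gamma_{b^*a}\gamma_{ab^*}=S_{ba}\gamma_{ab}\gamma_{ba}$. Hence
$$\mathsf Q_{ab^*}=\mathsf Q_{ab}\,R_{ji}(y,x).$$
By (A.3), statement (A.4) now holds for all colours. If $j\in I_0$, passing from $b$ to $b^*$ keeps the sign, because (A.3) then has sign $+$. If $j\notin I_0$, the colours $b$ and $b^*$ lie over different nodes. The sign for $i=j\in\tau I_+$ is $-$, because $R_{ii}$ is symmetric.

### A.5. Crossings and curls

We construct $\psi_{ij}$ satisfying
$$x_1\psi_{ij}-\psi_{ij}x_2=\delta_{ij}-\delta_{i,\tau j}\,e=\psi_{ij}x_1-x_2\psi_{ij}.\tag{A.5}$$
This pair of equations is invariant under $\rho$. Indeed, $\rho$ exchanges $1$ with $e$, and it exchanges the two outer expressions up to sign. Consider a matrix entry $F_aF_b\to F_{b'}F_{a'}$.

* If $b'\ne b$, the operator $\phi\mapsto x_1\phi-\phi x_2$ is invertible. Let the entry be the unique solution of the first equation. It also solves the second, because $x_1+x_2$ commutes with $1$ and with $e$.
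* If $b'=b$, the entry must vanish unless $a'=a$. For $b\ne a,a^*$, take it to be $\gamma_{ab}c_{ab}$.
* For $a\in\mathbb A$, take $\gamma_{aa}c_{aa}$ on $F_aF_a$. It solves (A.5) by (V2). Its successive rotations give the entries for $(a^*,a)$, $(a^*,a^*)$ and $(a,a^*)$.

A solution of (A.5) is determined by the coefficients of the $c_{ab}$, and these are the $\gamma_{ab}$. Hence $\rho(\psi_{ij})=r\,\psi_{\tau j,i}$.

We next compute $\operatorname{cl}(\psi_{ii})$ on the colour $a$. The entry of $\psi_{ii}$ on $F_aF_b$ has identity part $1/(x_1-x_2)$ if $b\neq a$. Closing it gives the residue of $P_{\tau i}(u)/(u+x)$ at $u=\zeta_{b^*}$. For $b=a$, the entry has the form $Gc_{aa}+G'$. Equation (A.5) gives $\varepsilon_aG/(\xi_1-\xi_2)+G'=1/(x_1-x_2)$, so (V4) yields the same formula.

If $i\in I_0$, the entry for $b=a^*$ also has a cup-cap part, whose closure is $-1/(2x)$. In that case $P_i(u)/(u+x)$ has residue $-1/(2x)$ at $u=0$. In all cases, the residue theorem gives
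$$\operatorname{cl}(\psi_{ii})=\operatorname{Res}_u\frac{P_{\tau i}(u)}{u+x}\in Z_\lambda[x].$$
This vanishes for $i\in I_0$. We have now established the signed forms of (C1)–(C4).

### A.6. The remaining relations

The new generators are unit multiples of those of $\mathfrak V$, up to crossingless terms. So by (V1), every 2-morphism is uniquely a sum $\sum_mD_m\phi_m$. Here $\phi_m$ assigns a power series over $\hat Z$ to each colouring of the strands of $m$. A polynomial over $Z_\lambda$ in the dots $x$ is determined by its expansion on any one colouring. Thus the standard diagrams are linearly independent over $\mathcal O$. Let $\mathcal L$ be their span.

*The quadratic relation.* Work modulo cup-caps. For $i\ne j$, statement (A.4) gives $\psi_{ji}\psi_{ij}=\pm\Pi_{ij}(x_1,x_2)$.

For $i=j$, the quotient is torsion-free over the dots, so we may invert $x_1-x_2$. Write $\psi=(x_1-x_2)^{-1}+s$, where $s$ exchanges the two dots. By (V2) and (A.4), $s^2=-(x_1-x_2)^{-2}$. Hence $\psi^2=0$.

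In either case, let $\Delta$ be the difference of the two sides, and let $m_0$ be the identity matching.

*The cubic relation.* The two sides of a triangle move have the same leading coefficient, which is the product of three factors $\gamma_{ab}$. Let $\Delta$ be their difference, and let $m_0$ be the triple crossing.

*Both differences lie in $\mathcal L$.* We treat the quadratic relation first, and then use it for the cubic one. In each case the coefficient $\Delta_{m_0}$ is zero. For every strand $\{p,p'\}$ of $m_0$, equation (A.5) expresses $L_{pp'}\Delta$ through diagrams with at most one crossing in the quadratic case, and at most two in the cubic case. So $L_{pp'}\Delta\in\mathcal L$, by Lemma 3.2 and the relations already proved.

Take $m$ with $\Delta_m\ne0$ and with the most crossings. Choose a strand $\{p,p'\}$ of $m_0$ that is not in $m$, and put $L=L_{pp'}|_m$. This form is $\pm x\pm y$, where $x$ and $y$ are the dots of two distinct strands of $m$. The product $L\Delta_m$ is the coefficient of $D_m$ in $L_{pp'}\Delta$. It is therefore a single polynomial $F$ over $Z_\lambda$, the same for all colourings and all lifts.

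Since $m_0$ joins $p$ and $p'$, we can colour the two strands of $m$ through these points so that $L$ has zero constant term. On this colouring $\Delta_m$ is a power series, so $F$ vanishes when $L=0$. Hence $L$ divides $F$ over $Z_\lambda$, and $\Delta_m=F/L$ on every colouring.

Subtract $D_mF/L$ from $\Delta$. By Lemma 3.2, the products with the forms $L_{pp'}$ remain in $\mathcal L$, so we can repeat the argument. It follows that $\Delta\in\mathcal L$.

This proves the signed forms of (C5) and (C6). By Lemma 3.2, $\mathcal L$ is closed under both compositions. It is thus a 2-category over $\mathcal O$ with the standard diagrams as a basis. For $I=\{i\}$ we have $r=1$, and it is defined over $\mathbb Z$. Under $\mathcal O\to\mathbb F_2$, all signs and all $r$ become 1, and $\Pi_{ij}$ becomes $Q_{ij}$. The reduction satisfies (C1)–(C7). This proves Theorem 3.5 for odd $d_i$. ∎
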